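\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb}
\usepackage[hmargin=1.08in,vmargin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\pr}{pr}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
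\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bO}{\mathbf O}
\newcommand{\bOb}{\overline{\mathbf O}}
\newcommand{\Op}{\overline{\mathrm{Op}}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}

\title{Contractibility of spaces of oper and $q$-oper structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every connected reductive complex group $G$, we show that the space of generic extended oper structures on an arbitrary meromorphic $G$-connection on a curve is homologically contractible. The same holds for $q$-difference, additive and elliptic difference connections. This confirms an expectation of Beraldo, Kazhdan and Schlank. We also answer a question of Arinkin: every meromorphic differential $G$-connection, reducible or not, has a non-degenerate generic oper structure.
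\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An oper structure on a connection is the analog, for a reductive group, of a cyclic vector. Over a formal punctured disc such structures always exist. This is due to Frenkel and Zhu \cite{FZ} for differential connections and to Kashyap and Singh \cite{KS} for $q$-connections. Over a curve, Arinkin \cite{Ar} constructed a possibly degenerate oper structure at the generic point of any meromorphic connection.

The geometric Langlands program asks for more than existence: the space of all choices should be contractible \cite{Ga,GLC4}. Beraldo, Kazhdan and Schlank \cite{BKS} proved this for classical groups and expected it for exceptional ones. Here we prove it for all reductive groups and all singularities, by an argument that treats differential and difference connections together.

Let $G$ be a connected reductive group over $\C$, with opposite Borel subgroups $B=TN$ and $B_-=TN_-$, simple roots $\alpha_1,\dots,\alpha_r$, root vectors $e_\alpha$ and flag variety $\cB=G/B$. Let $c=s_1\cdots s_r$ be the Coxeter element. Let $X$ be a smooth connected projective curve and $K=\C(X)$. We consider two cases.
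\begin{itemize}
\item \emph{The differential case.} Fix a nonzero rational vector field $\partial$ on $X$, and put
\[
\cC=\fg,\qquad A^g=\Ad(g)A+\partial(g)g^{-1},\qquad \bO=\fb+\textstyle\sum_i\C^\times e_{-\alpha_i}.
\]
\item \emph{The difference case.} Fix an automorphism $\sigma$ of $X$ of infinite order, and put
\[
\cC=G,\qquad A^g=\sigma(g)Ag^{-1},\qquad \bO=B\dot cB .
\]
\end{itemize}
The second case comprises $t\mapsto qt$ with $q$ not a root of unity (the setting of \cite{FKSZ}), the shift $t\mapsto t+1$, and non-torsion translations of elliptic curves.

A \emph{connection} is an element $A\in\cC(K)$. A flag $b=g^{-1}B\in\cB(K)$ is an \emph{oper structure} on $A$ if $A^g\in\bO(K)$. It is an \emph{extended oper structure} if $A^g\in\bOb(K)$, where $\bOb$ is the closure of $\bO$ in $\cC$.

For a variety $Y$ and a scheme $S$ of finite type, a \emph{family} of points of $Y(K)$ over $S$ is a morphism to $Y$ from an open subset of $X\times S$ that meets every fiber $X\times\{s\}$, taken up to shrinking this subset. Families of extended oper structures on $A$ form a functor $\Op(A)$, which is the space studied in \cite{BKS}. Its homology is that of the homotopy colimit of the spaces $S(\C)$ over all affine $S\to\Op(A)$.

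\begin{theorem}\label{thm:main}
In both cases, for every connected reductive $G$ and every connection $A$, the space $\Op(A)$ has the integral homology of a point.
\end{theorem}

If $A$ is irreducible, all its extended oper structures are oper structures. For reducible differential connections, Arinkin \cite[\S1.2]{Ar} left open whether an oper structure exists. Our method settles this too.

\begin{theorem}\label{thm:nondeg}
In the differential case, every connection admits an oper structure.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem~\ref{thm:main} has a concrete form (Proposition~\ref{prop:model}). Let $X=\mathbb P^1$ and embed $\cB$ in $\mathbb P(V)$. Then the space of nonzero polynomials $v\in V[t]$ for which $[v]$ is an extended oper structure is acyclic. We make no claim about its fundamental group.
\item In \cite{BKS}, the Steinberg $D$-module on the stack of local systems is identified with the direct image of the dualizing sheaf of the stack of generic opers. As noted there, contractibility was the only missing input for exceptional groups.
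\item By \cite{GLC4}, the geometric Langlands conjecture is equivalent to contractibility for irreducible connections without singularities, and for classical groups it is deduced there from \cite{BKS}. Theorem~\ref{thm:main} supplies this input for all groups. Its proof uses nothing from the Langlands correspondence.
\end{enumerate}
\end{remark}

\subsection{Relation with earlier work}
Two cases of Theorem~\ref{thm:main} were known, both differential and with coefficients of characteristic zero. For classical groups, \cite{BKS} reduces the oper condition to a few quadratic equations on one vector and applies a Lefschetz estimate. That count fails already for $G_2$. For exceptional groups, the case of irreducible connections without singularities follows from the full geometric Langlands theorem \cite{GLC4,GLC5}. We know of no earlier result for singular or reducible connections in exceptional type, or on contractibility in the difference case.

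Several ideas are borrowed. Combining deformation with properness is Arinkin's strategy for existence \cite{Ar}. Removing obstructions by allowing poles at an auxiliary point is a version of comb smoothing \cite{KMM,GHS}. Our model of $\Op(A)$ is a variant of Drinfeld's quasi-maps, as used in \cite{Bar,BKS}. The count in Section~\ref{sec:levi} is in the spirit of Tsen's theorem and of \cite{BKS}. Lemma~\ref{lem:determinacy} adapts the quasi-openness of the Lang map from \cite[Section~4]{KS}; for differential connections see also \cite{BV}.

\subsection{Ideas of the proofs}
If $A$ preserves a parabolic subgroup, we stratify flags by their position relative to it. All strata but one have vanishing compactly supported cohomology, and the remaining one belongs to the Levi quotient. So we may assume $A$ irreducible.

Next we show that the cohomology of $\Op(A)$ is unchanged when an irreducible $A$ is deformed. The difficulty is that, in a family of oper structures, apparent singularities may run into the singular points of $A$ or the fixed points of $\sigma$. We therefore begin with deformations that are trivial to high order at those points. Along these, every family of oper structures can be carried with bounded degree (Theorem~\ref{thm:lift}), which kills the vanishing cycles. An arbitrary deformation is a limit of such special ones, and a two-out-of-three argument handles it (Theorem~\ref{thm:constancy}).

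Finally, pairs consisting of a connection and an oper structure on it are parametrized by tuples of rational functions subject to no equations. Spaces of such tuples are highly connected. A cohomology class of $\Op(A)$ spreads out over such a space, so it is trivial.

\subsection*{Organization}
Section~\ref{sec:prelim} sets up finite-dimensional models. Section~\ref{sec:levi} treats reducible connections. Sections~\ref{sec:lift} and~\ref{sec:constancy} contain the deformation theory. Theorems~\ref{thm:main} and~\ref{thm:nondeg} are proved in Sections~\ref{sec:proof} and~\ref{sec:nondeg}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We write $*$ for the group law of $\cC$, that is, addition or multiplication. Let $\fg=\bigoplus\fg_j$ be the grading by height. In the differential case $\bOb=\fg_{\geq-1}$. In the difference case $\bOb$ is the union of the Bruhat cells of the subwords of $c$. It is smooth, because the letters of $c$ are distinct, and its tangent space at $1$ is $\fg_{\geq-1}$. In both cases $\bO$ is isomorphic to the complement of some coordinate hyperplanes in an affine space.

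A connection is \emph{reducible} if it is gauge equivalent to one with values in a proper parabolic subgroup or subalgebra. Every point of $\bOb\setminus\bO$ lies in a proper standard parabolic, so extended oper structures on irreducible connections are oper structures. The functor $\Op(A)$ depends only on the gauge class of the image of $A$ for the adjoint group.

An \emph{orbit} is an orbit of $\sigma$ on $X(\C)$. In the differential case, every point counts as an orbit and as a fixed point. In the difference case an orbit is either infinite or a fixed point. At a fixed point there is a coordinate $t$ with $\sigma(t)=qt$, where $q$ is not a root of unity, or with $\sigma(t)=t/(1+t)$. We put $F=\C((t))$.

Cohomology is taken in the classical topology, with coefficients in an arbitrary field $\Bbbk$. An inverse system is \emph{pro-zero} if every term receives the zero map from some later term. Pro-zero systems are closed under subquotients and extensions. A system of finite-dimensional spaces is pro-zero exactly when its limit vanishes, and $\varprojlim$ is exact on such systems. ``Very general'' means outside a countable union of proper closed subvarieties.

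\subsection{A polynomial model}
Fix a point $\infty\in X$. Let $D_m$ be $m$ times the reduced divisor $\{\sigma^j(\infty):|j|\leq m\}$; in the differential case $D_m=m\infty$. Put
\[
\Gamma_m=H^0(X,\cO(D_m)),\qquad \Gamma=\textstyle\bigcup_m\Gamma_m .
\]
Then $\Gamma$ is the ring of functions regular off the orbit of $\infty$, and $\deg D_{m+1}/\deg D_m\to1$. If $\phi\in\Gamma$ has a pole of order greater than $\deg D_m$ at $\infty$, comparing orders at $\infty$ shows that
\begin{equation}\label{eq:direct}
\text{the sum }\textstyle\sum_{j\geq0}\phi^j\,\Gamma_m\text{ is direct.}
\end{equation}

Fix an irreducible representation $V$ with regular highest weight, so that $\cB\subset\mathbb P(V)$. For a family of connections $(A_s)_{s\in S}$, let
\[
W_m\subset S\times\bigl((\Gamma_m\otimes V)\setminus0\bigr)
\]
consist of the pairs $(s,v)$ such that $[v]$ is an extended oper structure on $A_s$. Locally on its base, a family of elements of $K$ is a fraction $p/Q$, where $p,Q$ are regular maps to some $\Gamma_k$ and $Q$ is nowhere zero. Its vanishing is the closed condition $p=0$. Hence $W_m$ is a closed subscheme. We denote its fibers by $W_m(A_s)$.

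The quotient $W_m/\mathbb G_m$ is projective over $S$, so the image of $W_m$ in $S$ is closed. The same construction for invariant points of partial flag varieties shows that the set of $s$ with $A_s$ reducible is a countable union of closed subvarieties. Its complement is denoted by $S^\irr$.

\begin{lemma}\label{lem:rescale}
Let $S$ be a scheme of finite type.
\begin{enumerate}
\item A family of points of $K^d$ over $S$ equals $p/Q$ for a continuous map $(p,Q):S(\C)\to\Gamma_k^d\times(\Gamma_k\setminus0)$, for $k$ large. Likewise, a family of points of $\cB(K)$ equals $[v]$ for a continuous map $v:S(\C)\to(\Gamma_k\otimes V)\setminus0$.
\item Two continuous maps to $W_m$ that have the same image in $S$ and the same flag at each point are homotopic over $S$ in some $W_{m'}$, through maps with these same flags.
\item A family of points of $\cB(K)$ lies in $g_0N_-(K)B/B$ for a single $g_0\in N(K)$.
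\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take local expressions $p_j/Q_j$ with values in $\Gamma_m$ on a finite open cover, a partition of unity $\rho_j$, and $\phi$ as in \eqref{eq:direct}. Put $(p,Q)=\sum_j\rho_j\phi^j(p_j,Q_j)$. Flags are treated in the same way.

(2) If the maps are $v$ and $v'$, use the segments from $v$ to $\phi v$ and from $\phi v$ to $v'$. They avoid $0$ by \eqref{eq:direct}.

(3) Write the family as $[v]$ with $v\in\Gamma_m\otimes V$. The big cell is defined by $\ell(v)\neq0$, where $\ell\in V^*$ is a lowest weight vector. Since $N\ell$ spans $V^*$, the function $u\mapsto\ell(uv)$ on the affine space $N$ is a nonzero polynomial with coefficients in $\Gamma_m$. Its degree is less than some $l$ independent of $v$. By \eqref{eq:direct} it is nonzero at $g_0^{-1}=(\phi,\phi^l,\phi^{l^2},\dots)$.
\end{proof}

\begin{proposition}\label{prop:model}
The homology of $\Op(A)$ is $\varinjlim_m H_*(W_m(A))$.
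\end{proposition}

\begin{proof}
Let $b:S\to\Op(A)$ with $S$ affine. The points of $S\times_{\Op(A)}W_m(A)$ are the pairs $(s,v)$ with $[v]=b_s$. For large $m$, the projection to $S(\C)$ has a continuous section by Lemma~\ref{lem:rescale}(1). By (2), this section is inverse to the projection on homology in the limit over $m$. Now take the homotopy colimit over $S$, which commutes with base change of presheaves.
\end{proof}

Put $H^i(A)=\varprojlim_mH^i(W_m(A),\Bbbk)$. This is dual to $H_i(\Op(A),\Bbbk)$; in particular it does not depend on $V$. Theorem~\ref{thm:main} says that $H^*(A)=\Bbbk$ for every field $\Bbbk$.

\subsection{Generization maps}
Fix a Hermitian norm on $\Gamma\otimes V$, and let $\Sigma_m\subset W_m$ be the set of unit vectors. Then $W_m\cong\Sigma_m\times\mathbb R$, and $\Sigma_m$ is a circle bundle over a projective $S$-scheme. So the projection $\pi:\Sigma_m\to S$ is proper, and the sheaves $\cF^i_m=R^i\pi_*\Bbbk$ are algebraically constructible, with stalks $H^i(W_m(A_s))$.

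Let $S$ be smooth and connected, $s\in S$, and $\eta\in S$ very general. Join $s$ to $\eta$ by a path whose other points are very general. Extending germs and transporting them along the path gives a map of inverse systems, and in the limit a map
\[
\gen_{S,s}:H^*(A_s)\longrightarrow H^*(A_\eta).
\]
A ball minus a proper subvariety is connected. Hence any finite number of levels of this map is independent of the choices, up to an isomorphism of the target. Injectivity and surjectivity of $\gen_{S,s}$ mean that the kernels, respectively the cokernels, are pro-zero. So these properties do not depend on the choices.

If $S'\subset S$ is a smooth connected subvariety through $s$ with very general point $\eta'$, then
\begin{equation}\label{eq:trans}
\gen_{S,s}=\gen_{S,\eta'}\circ\gen_{S',s}
\end{equation}
in the same sense. Indeed, for finitely many levels choose an adapted Whitney stratification, and slide $\eta'$ towards $s$ inside the open stratum of $S'$.

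\begin{lemma}\label{lem:prozero}
Let $(\mathcal G_m)$ be an inverse system of constructible sheaves on a variety. Suppose that its stalks are pro-zero outside a countable union $Z$ of closed subvarieties. Then for each $m$, some map $\mathcal G_{m'}\to\mathcal G_m$ vanishes outside a Zariski closed subset contained in $Z$.
\end{lemma}

\begin{proof}
The closures of the supports of the images of $\mathcal G_{m'}\to\mathcal G_m$ decrease with $m'$, so they stabilize. A very general point of a component of the stable set lies in all these supports, hence in $Z$. As $\C$ is uncountable, the whole component lies in $Z$.
\end{proof}

\section{Reduction to Levi subgroups}\label{sec:levi}

Let $P=LU$ be a standard parabolic subgroup. We equip $L$ with the Coxeter element that is a subword of $c$.

\begin{proposition}\label{prop:levi}
Suppose that $A$ has values in $P$ or in its Lie algebra, and let $A_L$ be the induced $L$-connection. Then $H^*(A)\cong H^*(A_L)$.
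\end{proposition}

\begin{proof}
Choose a dominant cocharacter $\chi$ with centralizer $L$. Stratify $W_m(A)$ by the sets $W_m^w$ on which $[v]\in P\dot wB/B$, where $w$ runs over coset representatives. The set $\bOb\cap P$, or $\bOb\cap\mathfrak p$, is the preimage of the corresponding set for $L$. So the closed stratum $W^1_m$ is $W_m(A_L)$, formed with the representation $V^U$. For these punctured cones $H^i=H^{i+1}_c$. It therefore suffices to show that $(H^i_c(W_m^w))_m$ is pro-zero for all $i$ when $\dot w\notin L$.

Let $\pr$ be the projection of $V$ onto the $\chi$-weight space containing the line $\dot wB$. The restriction $H_c^i(W_{m'}^w)\to H_c^i(W_m^w)$ factors through $H^i_c$ of $W_{m'}^w\cap\pr^{-1}(\Gamma_m\otimes V)$. Fix $m$, and apply the Leray spectral sequence and Lemma~\ref{lem:prozero} to the maps from these varieties to $\Gamma_m\otimes V$. We are reduced to showing that
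\begin{equation}\label{eq:fiber}
\bigl(H^i_c(W^w_{m'}\cap\pr^{-1}(v_0))\bigr)_{m'}\quad\text{is pro-zero for every $v_0$ and $i$.}
\end{equation}

We may assume the fiber is nonempty for large $m'$. Then $[v_0]=l\dot wB$ with $l\in L(K)$. Put $A'=A^{l^{-1}}$, $U^w=U\cap\dot wN_-\dot w^{-1}$ and $\bOb_w=\dot w\bOb\dot w^{-1}$. The union of the fibers is identified with the set $Y$ of $u\in U^w(K)$ such that
\[
\text{(i)}\quad lul^{-1}v_0\in\Gamma\otimes V,\qquad\qquad
\text{(ii)}\quad (A')^{u^{-1}}\in\bOb_w(K).
\]
Let $u_\beta$ be the root coordinates on $U^w$. Their weights $n_\beta=\langle\beta,\chi\rangle$ are the positive weights of $\chi$ on $\fg/\Ad(\dot w)\fb$.

\emph{Equations for \textup{(ii)}.} The connection $(A')^{u^{-1}}$ lies in $\mathbb U=\fu+A'_L$, respectively $\mathbb U=UA'_L$. This is an affine space over $K$, which $\chi$ contracts to $A'_L$. The variety $\bOb_w$ is closed, smooth and $\chi$-stable. Thus it contains $A'_L$, and $\mathbb U\cap\bOb_w$ is the set attracted to this fixed point in $\bOb_w$. That set is smooth, and its tangent space is the positive part of the tangent space of $\bOb_w$. By the graded Nakayama lemma it is cut out in $\mathbb U$ by homogeneous equations, whose weights $n'_\gamma$ are the positive weights of the normal space of $\bOb_w$ at $A'_L$.

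These are the positive weights of $\fg/\Ad(\dot w)\fg_{\geq-1}$. This is clear in the differential case. In the difference case, the fixed locus $\bOb_w\cap L$ is closed and bi-invariant under $B\cap L$. So it is connected and contains $1$, and the weights can be computed at $1$. Consequently
\begin{equation}\label{eq:excess}
\sum_\beta n_\beta-\sum_\gamma n'_\gamma=\sum_{i=1}^r\max\bigl(0,-\langle w\alpha_i,\chi\rangle\bigr)>0,
\end{equation}
because $w^{-1}\chi$ is not dominant.

\emph{The count.} The map $u\mapsto lul^{-1}v_0$ is a closed embedding over $K$. Hence (i) bounds the poles of the $u_\beta$ off the orbit of $\infty$ by a fixed effective divisor $E$. Let $Y_k\subset Y$ be defined by $u_\beta\in H^0(\cO(E+n_\beta D_k))$. The systems of closed embeddings $(Y_k)$ and $(W^w_{m'}\cap\pr^{-1}(v_0))$ are cofinal in each other.

On the vector space $\bigoplus_\beta H^0(\cO(E+n_\beta D_k))$, condition (i) is the vanishing of polar parts of bounded order at a fixed finite set. It imposes a number of equations independent of $k$. The $\gamma$-th equation of (ii) is a polynomial over $K$ of weighted degree at most $n'_\gamma$ in the $u_\beta$ and their first derivatives or shifts. Its values lie in $H^0(\cO(E'+n'_\gamma D_{k+1}))$ for a fixed $E'$. By Riemann--Roch and \eqref{eq:excess}, $Y_k$ is cut out in $\C^{a}$ by $a'$ equations, where $a-a'\to\infty$ with $k$.

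The complement $\C^a\setminus Y_k$ is a union of $a'$ smooth affine open sets, so its cohomology vanishes in degrees $\geq a+a'$. By Poincar\'e duality its $H^i_c$ vanishes for $i\leq a-a'$. Thus $H^i_c(Y_k)=0$ for $i<a-a'$, which proves \eqref{eq:fiber}.
\end{proof}

\section{Deformation of oper structures}\label{sec:lift}

From now on $G$ is adjoint, of dimension $d$.

\subsection{Admissible deformations}
For a $\C$-algebra $R$, let $G_\nu(R)$ and $\cC_\nu(R)$ be the kernels of reduction modulo $t^\nu$ on $G(R[[t]])$ and $\cC(R[[t]])$. We write $\exp_\cC$ for the exponential map of $\cC$, which is the identity in the differential case.

\begin{lemma}\label{lem:determinacy}
Let $A$ be a connection and $t$ a coordinate at a fixed point. There are $\nu'\geq\nu\geq1$ such that, for every $R$, each element of $A*\cC_{\nu'}(R)$ equals $A^h$ for a unique $h\in G_\nu(R)$.
\end{lemma}

\begin{proof}
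For $\xi$ of large valuation we have $A^{\exp\xi}=A*\exp_\cC(\mathsf d\xi+\mathsf q(\xi))$. Here $\mathsf d\xi$ is $\partial\xi+[\xi,A]$ or $\Ad(A^{-1})\sigma\xi-\xi$, and $\mathsf q$ collects the terms of degree at least two.

Let $\theta$ be $t\,d/dt$, $\sigma$ or $t^{-1}(\sigma-1)$ in the differential, multiplicative and additive cases respectively. Then $\theta t^j=\theta_jt^j+\cdots$, with pairwise distinct numbers $\theta_j=j$, $q^j$ or $-j$. A nonzero element of $F[\theta]$ therefore sends $t^j$ to $\varpi(\theta_j)t^{j+a}+\cdots$ for a fixed integer $a$ and a nonzero polynomial $\varpi$. So it maps $t^jR[[t]]$ bijectively onto $t^{j+a}R[[t]]$ for large $j$.

The ring $F[\theta]$ is left and right Euclidean, so row and column operations make the matrix $\mathsf d$ diagonal. The diagonal entries are nonzero, since the kernel of $\mathsf d$ on $\fg(F)$ is finite-dimensional over $\C$. Hence there is $l\geq0$, independent of $R$, such that for all large $j$ the map $\mathsf d$ is injective on $t^j\fg(R[[t]])$, with image containing $t^{j+l}\fg(R[[t]])$. After increasing $l$, we also have
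\[
\val(\mathsf q(\xi)-\mathsf q(\xi'))\geq\val(\xi-\xi')+\nu-l
\qquad\text{for }\xi,\xi'\in t^\nu\fg(R[[t]])
\]
and all large $\nu$. Take a large $\nu>2l$ and $\nu'=\nu+l$. For $\val\zeta\geq\nu'$, the map $\xi\mapsto\mathsf d^{-1}(\zeta-\mathsf q(\xi))$ is a contraction of $t^\nu\fg(R[[t]])$. It has a unique fixed point.
\end{proof}

We fix an open embedding $\kappa:Y_\kappa\to\cC$, where $Y_\kappa\subset\bA^d$ is a complement of finitely many hyperplanes, $0\in Y_\kappa$, and $\kappa(0)$ is the neutral element. In the differential case $\kappa(z)=\sum z_je_j$ for a basis $e_1,\dots,e_d$ of $\fg$ consisting of nilpotent elements. In the difference case $\kappa$ parametrizes the big cell $N_-TN$.

Given $A$, define a finite set $\Xi\subset X$. In the differential case it consists of $\infty$, the poles of $A$, and the zeros and poles of $\partial$. In the difference case it is the set of fixed points.

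\begin{definition}
A vector $f\in K^d$ is \emph{admissible} for $A$ if it vanishes at each point of $\Xi$ to at least the order $\nu'$ of Lemma~\ref{lem:determinacy}. In the differential case we also require that the $f_j$ have only simple poles and that no two share a pole. We put
\[
A_\lambda=A*\kappa(\lambda f)
\]
for $\lambda$ in the open subset of $\bA^1$ where this is defined.
\end{definition}

Let $(R,\fm)$ be a complete noetherian local $\C$-algebra with residue field $\C$, and put $R'=R[[\mu]]$. Let $K_R$ be the local ring of $X_R$ at the generic point of the closed fiber. Its elements are fractions $p/Q$ with $p,Q\in R\otimes\Gamma$ and $Q\not\equiv0\bmod\fm$.

\begin{theorem}\label{thm:lift}
Let $f$ be admissible for $A$, let $\lambda_0\in R$, and let $b\in\cB(K_R)$ be an oper structure on $A_{\lambda_0}$. Then $b$ extends to an oper structure $b'\in\cB(K_{R'})$ on $A_{\lambda_0+\mu}$.
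\end{theorem}

The point is that $b'$ is defined over $K_{R'}$ and not only over $K_R[[\mu]]$: its degree is bounded. The proof occupies the rest of this section.

\subsection{The linearized equation}

\begin{lemma}\label{lem:gallery}
Let $\mathcal Y_k\subset\cB^{k+1}$ be the variety of sequences of flags in which consecutive members have relative position $c$. For large $k$:
\begin{enumerate}
\item Zariski locally on $\cB\times\cB$, the map recording the two ends lifts to an open embedding of $\mathcal Y_k$ into $\cB\times\cB\times\bA^l$, for some $l$;
\item the Borel subalgebras of the members of any such sequence span $\fg$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the positive braid monoid of an irreducible Weyl group with Coxeter number $h$, one has $\mathbf c^h=\mathbf w_0^2$ \cite{BS}. So for any $G$ and large $k$ we can write $\mathbf c^k=\mathbf s_{i_1}\cdots\mathbf s_{i_l}\mathbf w_0$.

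When $\ell(ww')=\ell(w)+\ell(w')$, two flags in position $ww'$ have a unique intermediate flag in positions $w,w'$. Inserting and deleting such flags identifies $\mathcal Y_k$, over $\cB\times\cB$, with the variety of sequences of type $(s_{i_1},\dots,s_{i_l},w_0)$; see \cite{De}. Sequences of type $(s_{i_1},\dots,s_{i_l})$ with a given start form an affine space, and position $w_0$ is an open condition. This gives (1).

An intermediate Borel subalgebra lies in the sum of its two neighbors, as one checks on the roots of a common torus. So the span is unchanged by these operations. Two opposite Borel subalgebras span $\fg$, which gives (2).
\end{proof}

Write $b=g^{-1}B$ with $g\in G(K_R)$, and put $C=A_{\lambda_0}^g\in\bO(K_R)$. Choose local equations $\mathsf E$ for $\bO$ near $C$ with independent differentials. Let $\mathcal R$ be a $K_R$-algebra to which $\partial$ or $\sigma$ extends. An \emph{$n$-solution} over $\mathcal R$ is an element $\xi\in\mu\,\fn_-(\mathcal R[\mu]/\mu^n)$ such that
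\begin{equation}\label{eq:solution}
\mathsf E\bigl(A_{\lambda_0+\mu}^{\exp(\xi)g}\bigr)=0 .
\end{equation}
Equivalently, it is a deformation $(\exp(\xi)g)^{-1}B$ of $b$ to an oper structure modulo $\mu^n$.

Let $\fo\subset\fg(K_R)$ be the tangent space of $\bO$ at $C$. Adding $\mu^n\eta$ to $\xi$ changes the left side of \eqref{eq:solution} by $\mu^n\cL\eta$ modulo $\mu^{n+1}$, where $\cL:\fn_-\to\fg/\fo$ is given in the two cases by
\begin{align*}
\cL\eta&=\partial\eta+[\eta,C],&\fo&=\fg_{\geq-1};\\
\cL\eta&=\Phi\eta-\eta,&\fo&=\Phi\fb+\fb,\qquad\text{where }\Phi=\Ad(C^{-1})\circ\sigma .
\end{align*}
An \emph{operator} means a matrix over $K_R[\partial]$ or $K_R[\sigma^{\pm1}]$.

\begin{lemma}\label{lem:inverse}
There is an operator $\Theta$ with $\cL\Theta=1$.
\end{lemma}

\begin{proof}
In the differential case, the $\fg_{-1}$-component of $C$ is a principal nilpotent. Bracketing with it maps $\fg_{-j}$ onto $\fg_{-j-1}$ for $j\geq1$. Choose splittings and solve $\cL\eta=\zeta$ one height at a time, starting from the lowest.

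In the difference case, Lemma~\ref{lem:gallery}(2) and Nakayama's lemma give $\fg=\sum_{j=0}^k\Phi^j\fb$ over $K_R$. So $\zeta=\sum_j\Phi^j\beta_j(\zeta)$ for $\fb$-valued operators $\beta_j$, and
\[
\zeta\equiv(\Phi-1)\sum_j\sum_{0\leq i<j}\Phi^i\beta_j(\zeta)\pmod\fb .
\]
Since $(\Phi-1)\fb\subset\fo$, we may project the double sum to $\fn_-$.
\end{proof}

Thus every $n$-solution extends to an $(n+1)$-solution, and the extensions form a torsor under $\ker\cL$. The operator $\Pi=1-\Theta\cL$ is a projection onto $\ker\cL$. It remains to choose the extensions so that their poles stay bounded.

\subsection{Local models}
For $x\in X(\C)$ with coordinate $t$, let $\cO_x=R[[t]]$, and let $\cK_x$ be its localization at $\fm\cO_x$. This is a local $K_R$-algebra with residue field $F$. Define $\cO'_x$ and $\cK'_x$ in the same way from $R'$. For an orbit $o$, let $\bA_o$ be the restricted product of the $\cK_x$, $x\in o$, with respect to the $\cO_x$.

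A \emph{lattice} is a subgroup $\prod_{x\in o}a_x\fn_-(\cO_x)$ of $\fn_-(\bA_o)$, with $a_x\in\cK_x^\times$ and $a_x=1$ for almost all $x$. It is \emph{standard} if all $a_x=1$. An operator maps each lattice into some lattice, and maps some lattice into any given one.

\begin{definition}
A \emph{local model} at $o$ with lattice $\Lambda$ is a tower of sets $\cdots\to M_2\to M_1=\{\mathrm{pt}\}$, with compatible maps from $M_n$ to the $n$-solutions over $\bA_o$, such that:
\begin{itemize}
\item[(M1)] For each $a\in M_n$ there is an $(n+1)$-solution $\xi$ such that every $\xi+\mu^n\eta$ with $\eta\in\Lambda\cap\ker\cL$ comes from an element of $M_{n+1}$ lying over $a$.
\item[(M2)] The solution given by an element of $\varprojlim M_n$ is defined over $\cK'_x$ for all $x\in o$, and over $\cO_x'$ for almost all $x\in o$.
\end{itemize}
\end{definition}

Call a point $x\notin\Xi$ \emph{good} if all our data are integral at $x$. This means that $g\in G(\cO_x)$, that $A_{\lambda_0+\mu}\in\cC(\cO'_x)$, that $C$ is an $\cO_x$-point of $\bO$ in the domain of the equations $\mathsf E$, and that $\cL$ and $\Theta$ have integral coefficients. Almost all points are good. An orbit is \emph{good} if all its points are. At a good orbit the integral solutions form a local model with the standard lattice, by Lemma~\ref{lem:inverse}. We call it the \emph{integral model}. The next three lemmas cover all orbits.

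\begin{lemma}\label{lem:model1}
Each point $x\in\Xi$ has a local model.
\end{lemma}

\begin{proof}
We keep $b$ fixed, vary the connection, and undo the variation by a gauge transformation. Choose a basis $\zeta_1,\dots,\zeta_l$ of $\Ad(g^{-1})\fo$ over $\cK_x$, scaled to lie in $t^{\nu'}\fg(\cO_x)$. In the difference case, take elements of $\Ad(g^{-1})\Phi\fb$ followed by elements of $\Ad(g^{-1})\fb$. Let $M_n=(\mu\,\cO_x[\mu]/\mu^n)^l$, and for $z\in M_n$ put
\[
A(z)=A_{\lambda_0}*\exp_\cC(z_1\zeta_1)*\cdots*\exp_\cC(z_l\zeta_l).
\]
Then $b$ is an oper structure on $A(z)$. Both $A(z)$ and $A_{\lambda_0+\mu}$ lie in $A*\cC_{\nu'}(R[\mu]/\mu^n)$. By Lemma~\ref{lem:determinacy} there is a unique $h\in G_\nu(R[\mu]/\mu^n)$ with $A_{\lambda_0+\mu}^h=A(z)$, and $h\equiv1\bmod\mu$. We send $z$ to the solution $h^{-1}b$. In the limit $h\in G(\cO'_x)$, which gives (M2).

For (M1), lift $z$ arbitrarily to $M_{n+1}$. Adding $\mu^n\eta$ to the resulting solution amounts to replacing $h$ by $h'=\exp(\mu^n\Ad(g^{-1})\eta)h$. If $\cL\eta=0$, then $A_{\lambda_0+\mu}^{h'}=A(z+\mu^nz')$, where $z'\in\cK_x^l$ is obtained from $\eta$ by a fixed operator. For $\eta$ in a small lattice, independent of $n$ and $z$, we have $z'\in\cO_x^l$ and $h'\in G_\nu$. By uniqueness, the new solution comes from $z+\mu^nz'$.
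\end{proof}

\begin{lemma}\label{lem:model2}
In the differential case each point $x\notin\Xi$ has a local model. If $x$ is good, the lattice can be taken to be $t^{-k}\fn_-(\cO_x)$ for any $k$.
\end{lemma}

\begin{proof}
Choose a formal coordinate with $\partial=d/dt$. By admissibility, the polar part of $A_\lambda$ is $\lambda e/t$ with $e\in\fg$ nilpotent, possibly zero. The maps $j-\lambda\ad e$ are invertible for $j\neq0$. So the regular part can be removed order by order. Conjugating $e$ into $\fn_-$ as well, we find $\gamma\in G(\cO'_x)$ with
\[
A_{\lambda_0+\mu}^\gamma=(\lambda_0+\mu)e/t,\qquad e\in\fn_- .
\]
Let $\gamma_0=\gamma\bmod\mu$. The flag $\gamma_0b$ lies in the big cell (compare the genericity of Miura opers in \cite{Fr}). Indeed, if over the residue field $F$ it lies in $N_-\dot wB/B$, then $\bO(F)$ meets $\Ad(\dot w^{-1})\fn_-(F)$, which forces $w=1$. Write $\gamma_0b=u^{-1}B$ with $u\in N_-(\cK_x)$, and put
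\[
\mathfrak e=\Ad(u^{-1})\fg_{-1}(\cK_x),\qquad
\fn^{(k)}=\bigoplus_{j\geq1}t^{-kj}\fg_{-j}(\cO_x),\qquad
\nabla\zeta=\partial\zeta+[\zeta,\lambda_0e/t].
\]
The Lie algebra $\fn^{(k)}$ contains $e$ and is stable under $t\partial$. We claim that for large $k$
\begin{equation}\label{eq:span}
t^{-1}\fn^{(k)}\subset\nabla\fn^{(k)}+\mathfrak e .
\end{equation}

Since $\nabla(t^jy)=t^{j-1}(j-\lambda_0\ad e)y$, the module $\nabla\fn^{(k)}$ consists of the elements of $t^{-1}\fn^{(k)}$ with residue in $\lambda_0[e,\fn_-(R)]$. Lemma~\ref{lem:inverse}, applied over $F$ in the gauge $u\gamma_0$, gives $\fn_-(F)=\nabla\fn_-(F)+\bar{\mathfrak e}$, where $\bar{\mathfrak e}$ is the reduction of $\mathfrak e$. By clearing the denominators of $u$, every element of $\bar{\mathfrak e}$ lifts to $\mathfrak e\cap\fn_-(R((t)))$. By Nakayama's lemma, the residues of finitely many such lifts generate $\fn_-(R)/\lambda_0[e,\fn_-(R)]$. These lifts lie in $t^{-1}\fn^{(k)}$ for large $k$, and \eqref{eq:span} follows.

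Let $M_n$ be the set of $h\in\exp(\mu\,\fn^{(k)}[\mu]/\mu^n)$ such that every $\mu$-coefficient of
\begin{equation}\label{eq:defect}
\bigl((\lambda_0+\mu)e/t\bigr)^h-\lambda_0e/t
\end{equation}
lies in $\mathfrak e$. This says exactly that $(uh\gamma)^{-1}B$ is an $n$-solution. In the limit $h\in N_-(R'((t)))$, so (M2) holds.

Lift $h\in M_n$ to $\exp(\mu\,\fn^{(k)}[\mu]/\mu^{n+1})$. The coefficient of $\mu^n$ in \eqref{eq:defect} lies in $t^{-1}\fn^{(k)}$. Multiplying $h$ by $\exp(\mu^n\zeta)$ changes it by $\nabla\zeta$. By \eqref{eq:span}, the lift can be chosen in $M_{n+1}$. The same multiplication changes $\xi$ by $\mu^n\iota(\zeta)$ for a fixed $\cK_x$-linear automorphism $\iota$ of $\fn_-(\cK_x)$. Hence (M1) holds for any lattice contained in $\iota(\fn^{(k)})$.

At a good point $e=0$, and multiplying $\gamma$ by a constant makes $u$ integral. Then $\iota$ is an automorphism of $\fn_-(\cO_x)$, so $\iota(\fn^{(k)})\supset t^{-k}\fn_-(\cO_x)$.
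\end{proof}

\begin{lemma}\label{lem:model3}
In the difference case each infinite orbit has a local model with any prescribed lattice $\Lambda$.
\end{lemma}

\begin{proof}
Use $\sigma$ to identify the local rings along the orbit with fixed rings $\cO\subset\cK$ and $\cO'\subset\cK'$. A solution becomes a sequence of flags $(b_j)_{j\in\mathbb Z}$ such that $b_{j+1}$ and $A_jb_j$ have relative position $c$. Here the $A_j\in G(\cK')$ are the components of $A_{\lambda_0+\mu}$.

Take $k$ so large that Lemma~\ref{lem:gallery} applies to $\mathcal Y_{2k}$, and that at the points with $|j|\geq k$ the data are good and $\Lambda$ is standard. After transport by the $A_j$, the flags $b_{-k},\dots,b_k$ form a point of $\mathcal Y_{2k}$. By Lemma~\ref{lem:gallery}(1), its deformations are freely parametrized by those of $b_{-k}$, $b_k$ and a vector $z$. Adding $\mu^n\eta$ to a solution changes $z$ by $\mu^n$ times a fixed $\cK$-linear function of $\eta_{-k},\dots,\eta_k$. Choose $a\in\cK^\times$ such that this function maps $\Lambda$ into $a\cO^l$.

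Let $M_n$ consist of the $n$-solutions for which $b_j$ is integral when $|j|\geq k$, and all coefficients of positive powers of $\mu$ in $z$ lie in $a\cO^l$. To lift such a solution, lift $z$ and $b_{\pm k}$, and then lift the remaining $b_j$ one at a time, moving outwards. This is possible over $\cO$ because both projections $\mathcal Y_1\to\cB$ are smooth. With our choice of $a$, this gives (M1). In the limit, $z$ and $b_{\pm k}$ are defined over the local ring $\cK'$. So are the flags between them, which gives (M2).
\end{proof}

\subsection{Gluing}
Fix a point $x_0$ in a good orbit $o_0$. Theorem~\ref{thm:lift} follows from the three lemmas and the next statement.

\begin{proposition}\label{prop:glue}
Suppose a local model is given at each orbit $o\neq o_0$, and that almost all of them are integral models. Then $b$ extends to an oper structure in $\cB(K_{R'})$ on $A_{\lambda_0+\mu}$ that comes from $\varprojlim M_n$ at each of these orbits.
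\end{proposition}

\begin{proof}
Let $\Lambda_o$ be the given lattices. Choose lattices $\Lambda_o'$ with $\Pi\Lambda'_o\subset\Lambda_o$, almost all standard. Let $\Lambda'_{o_0}$ be the standard lattice enlarged by allowing a pole of order $k$ at $x_0$. By Weierstrass preparation, $\prod_o\Lambda'_o$ is given by a relative Cartier divisor on $X_R$. For large $k$ its line bundle has vanishing $H^1$. Hence
\begin{equation}\label{eq:adeles}
\fn_-(\bA)=\fn_-(K_R)+\textstyle\prod_o\Lambda_o',
\end{equation}
where $\bA$ is the restricted product of all the $\cK_x$. By Lemma~\ref{lem:model2} or~\ref{lem:model3}, there is a local model at $o_0$ with lattice $\Lambda_{o_0}\supset\Pi\Lambda'_{o_0}$.

Suppose that an $n$-solution over $K_R$ comes from an element $a_o\in M_n$ at every orbit $o$. Extend it to an $(n+1)$-solution $\xi$ over $K_R$. The local solutions provided by (M1) have the form $\xi+\mu^n\eta_o$ with $\cL\eta_o=0$. We may take $\eta_o=0$ for almost all $o$, because $\xi$ is integral almost everywhere. By \eqref{eq:adeles}, write $\eta_o=\zeta+\eta'_o$ with $\zeta\in\fn_-(K_R)$ and $\eta'_o\in\Lambda'_o$. Applying $\Pi$ gives
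\[
\xi+\mu^n\Pi\zeta=(\xi+\mu^n\eta_o)-\mu^n\Pi\eta'_o,\qquad\Pi\eta'_o\in\Lambda_o\cap\ker\cL .
\]
So the left side is an $(n+1)$-solution over $K_R$ that comes from an element over $a_o$ at every orbit.

By induction we obtain a solution $\xi$ over $K_R[[\mu]]$. By (M2), one relative effective divisor $E$ on $X_{R'}$ bounds all its local components. Modulo $\mu^n$, the coordinates of $\xi$ are therefore global sections of $\cO(E)$, since this can be checked on completed local rings. By the theorem on formal functions they lie in $H^0(X_{R'},\cO(E))\subset K_{R'}$. Finally, \eqref{eq:solution} holds over $K_{R'}$ because this ring embeds in $K_R[[\mu]]$.
\end{proof}

\section{From admissible to arbitrary deformations}\label{sec:constancy}

\subsection{Vanishing cycles}

\begin{proposition}\label{prop:line}
Let $f$ be admissible for $A$, and let $S\subset\bA^1$ be the base of the family $A_\lambda$. Then $\gen_{S,s}$ is bijective for every $s\in S^\irr$.
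\end{proposition}

\begin{proof}
For a topological space $\cT$ over $S$, let $\cT_0$ be the fiber over $s$, and $\cT_+$ the preimage of a short open segment starting at $s$. Let $\mathcal H^j_\cT$ be the local cohomology sheaves of $\cT_0\cup\cT_+$ along $\cT_0$. There is a spectral sequence
\[
H^{i-j}(\cT_0,\mathcal H^j_\cT)\Longrightarrow H^{i}(\cT_0\cup\cT_+,\cT_+),
\]
functorial for continuous maps over $S$. The sheaves vanish when $\cT$ is a product with a disc around $s$. For $\cT=\Sigma_m$, the long exact sequence of the pair shows that the kernel and cokernel of generization at level $m$ are a quotient and a subspace of the abutment.

We will construct, for each $m$, a map $\rho:\Sigma_m\to\Sigma_{m'}$ over $S$ that is homotopic over $S$ to the inclusion and induces zero on all the sheaves $\mathcal H^j$. A composite of $i+1$ such maps is zero on the abutment in degree $i$. It acts on the kernels and cokernels as the inclusion does. So these are pro-zero, as required.

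Let $z\in\Sigma_m$ lie over $s$, and let $R$ be the completed local ring of $W_m$ at $z$. Let $(\lambda_0,v)$ be the tautological $R$-point. Since $A_s$ is irreducible, $[v]$ is an oper structure on $A_{\lambda_0}$. Extend it by Theorem~\ref{thm:lift} and clear denominators. We get an $R'$-point $(\lambda_0+\mu,v')$ of some $W_k$ and an element $a\in R'\otimes\Gamma_k$, nonzero at the closed point, with $v'\equiv av\bmod\mu$.

These are finitely many polynomial equations over the local ring of $W_m\times\bA^1$ at $(z,0)$. By Artin approximation \cite{Art}, they have a convergent solution with the same value at the closed point. So there are a neighborhood $\cU$ of $z$ in $\Sigma_m$, a disc $\mathbb D$ around $s$, and continuous maps
\[
\Psi:\cU\times\mathbb D\to W_k\ \text{ over }\mathbb D,\qquad a:\cU\to\Gamma_k\setminus0,\qquad\text{with }\ \Psi(y,\pi(y))=a(y)\cdot y .
\]
After shrinking $\cU$, the function $a$ is defined on its closure and takes values in a closed ball not containing $0$. By Tietze's theorem it extends to a nowhere zero continuous function on $\Sigma_m$.

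Cover the compact fiber over $s$ by finitely many such sets $\cU_j$, with data $\Psi_j,a_j$. Let $\rho(y)$ be $\prod_ja_j(y)\cdot y$, normalized to unit length. For large $m'$ it is homotopic to the inclusion by Lemma~\ref{lem:rescale}(2). On $\cU_j$ it is the composite of $y\mapsto(y,\pi(y))$ and the normalization of
\[
(y,\lambda)\longmapsto\prod_{j'\neq j}a_{j'}(y)\cdot\Psi_j(y,\lambda).
\]
Thus $\rho$ factors locally through a product with $\mathbb D$, and it induces zero on the sheaves $\mathcal H^j$.
\end{proof}

\subsection{Arbitrary families}

\begin{lemma}\label{lem:perturb}
Fix $A$. Let $p\in\Gamma_k^d$ and $Q\in\Gamma_k\setminus0$ depend regularly on a point $y$ of an irreducible variety. There is $\phi\in K$ such that the vector
\[
f(y,\delta)=\left(\frac{p_j(y)}{Q(y)+j\delta\phi}\right)_{1\leq j\leq d}
\]
is admissible for $A$ for very general $(y,\delta)$, where $\delta\in\C$.
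\end{lemma}

\begin{proof}
Take $\phi$ with poles of large order at each point of $\Xi$ and no other poles. Then $f$ vanishes to high order on $\Xi$ when $\delta\neq0$. This finishes the difference case.

In the differential case $p$ and $Q$ are regular off $\Xi$. Add a constant to $\phi$ so that it has no zero in common with $Q(y)$ for general $y$. The poles of $f_j$ are then bounded by the fiber of the nonconstant function $Q(y)/\phi$ over $-j\delta$. For general $\delta$ these fibers are reduced and disjoint.
\end{proof}

\begin{theorem}\label{thm:constancy}
For any family of connections over a smooth connected variety $S$ and any $s\in S^\irr$, the map $\gen_{S,s}$ is bijective.
\end{theorem}

\begin{proof}
After shrinking $S$, write $A_y=A_s*\kappa(p(y)/Q(y))$ with $p(s)=0$. Apply Lemma~\ref{lem:perturb} to $A_s$, and consider the family
\[
A_s*\kappa\bigl(\lambda f(y,\delta)\bigr)
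\]
over the open set $\widetilde S$ of points $(y,\delta,\lambda)\in S\times\bA^2$ where it is defined. For $i=0,1$, let $S_i\subset\widetilde S$ be the slice $\lambda=i$, with very general point $\eta_i$, and put $z_i=(s,0,i)$. Let $\ell$ be the line through $z_0$ and $z_1$, with very general point $\eta_\ell$. The family is constant on $S_0$ and on $\ell$. The original family is its restriction to $\{\delta=0\}\subset S_1$.

The connections at $\eta_0$ and $\eta_1$ are irreducible, because those at $z_0$ and $z_1$ are. The line through $\eta_i$ in the $\lambda$-direction carries an admissible deformation and contains very general points of $\widetilde S$. So $\gen_{\widetilde S,\eta_0}$ and $\gen_{\widetilde S,\eta_1}$ are bijective by Proposition~\ref{prop:line}.

Now apply \eqref{eq:trans} to $z_0\in S_0$, $z_0\in\ell$, $z_1\in\ell$ and $z_1\in S_1$, in this order. It shows successively that
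\[
\gen_{\widetilde S,z_0},\qquad\gen_{\widetilde S,\eta_\ell},\qquad\gen_{\widetilde S,z_1},\qquad\gen_{S_1,z_1}
\]
are bijective. For $\eta$ very general in $S\subset S_1$ we also have
\[
\gen_{S_1,z_1}=\gen_{S_1,\eta}\circ\gen_{S,s}.
\]
Hence $\gen_{S,s}$ is injective and $\gen_{S_1,\eta}$ is surjective.

Injectivity is now proved for every family at every irreducible member. In particular it applies to $\gen_{S_1,\eta}$. That map is therefore bijective, and so is $\gen_{S,s}$.
\end{proof}

We also need the following fact, which in the differential case is Arinkin's theorem.

\begin{corollary}\label{cor:nonempty}
Every connection $A$ has an extended oper structure.
\end{corollary}

\begin{proof}
Write $A=A'*\kappa(p/Q)$ with $A'\in\bO(K)$. In the difference case take $A'=\dot cg_0$, with $g_0$ given by Lemma~\ref{lem:rescale}(3) for the flag $\dot c^{-1}AB$. Apply Lemma~\ref{lem:perturb} to $A'$, and consider the family $A'*\kappa(\lambda f(\delta))$ over an open subset of $\bA^2$.

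For very general $\delta$, Theorem~\ref{thm:lift} with $R=\C$ and $\lambda_0=0$ shows that the closed image of some $W_m$ contains the whole slice with this value of $\delta$. Infinitely many $\delta$ share the same $m$. So this image is the whole base, including the point $(\delta,\lambda)=(0,1)$.
\end{proof}

\section{Proof of contractibility}\label{sec:proof}

\subsection{Highly connected parameter spaces}
Let $Y\subset\bA^l$ be a complement of finitely many hyperplanes. Let $\mathsf A:Y(K)\to\cC(K)$ be a map that takes families to families, and let $a\in Y(K)$ be a point with $\mathsf A(a)$ irreducible. Put $d_k=\dim\Gamma_k$ and
\[
\Omega_k(\mathsf A,a)=\{(p,Q)\in\Gamma_k^l\times\Gamma_k:\ Q\neq0,\ a+p/Q\in Y(K)\}.
\]
This open subset of a vector space carries the family of connections $\mathsf A(a+p/Q)$.

\begin{lemma}\label{lem:connected}
Let $\Omega=\Omega_k(\mathsf A,a)$. The complement of $\Omega^\irr$ in $\Gamma_k^{l+1}$ is a countable union of closed subvarieties of codimension at least $d_k$. Every subset of $\Omega$ that contains $\Omega^\irr$ and is open in the classical topology is $(2d_k-2)$-connected.
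\end{lemma}

\begin{proof}
The complement is a countable union of closed cones. All nonzero points of the $d_k$-dimensional subspace $\{p=0\}$ give the irreducible connection $\mathsf A(a)$. So each cone meets this subspace only at the origin, and has codimension at least $d_k$.

A piecewise linear sphere of dimension at most $2d_k-2$ in the open set bounds a disc in the vector space. A generic small translate of the disc misses all the cones.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $\Omega=\Omega_k(\mathsf A,a)$ with $2d_k-2\geq i+1$. Let $s\in\Omega^\irr$ and $(\alpha_m)\in H^i(A_s)$. For each $m$ there are a Zariski open set $\cU\supset\Omega^\irr$ and a class in $H^i(W_m|_\cU)$ that restricts to $\alpha_m$ on the fiber over $s$.
\end{lemma}

\begin{proof}
Fix $j$ and write $\cF_m=\cF^j_m$. At a very general point $\eta$, the images of $\cF_{m'}\to\cF_m$ stabilize as $m'$ grows. The stable image is a local system $\cE_m$ on a dense Zariski open set, and its stalk at $\eta$ is the image of $H^j(A_\eta)$.

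Let $y\in\Omega^\irr$. By Theorem~\ref{thm:constancy}, $\gen_{\Omega,y}$ is surjective. So near $y$, the local system $\cE_m$ is spanned by sections of $\cF_m$ over a ball around $y$, and it has trivial monodromy in that ball. By Lemma~\ref{lem:connected}, every hypersurface meets $\Omega^\irr$, and $\Omega$ is simply connected. Hence $\cE_m$ extends to a constant sheaf on $\Omega$.

Let $\cF'_m\subset\cF_m$ be the subsheaf of sections that lie generically in $\cE_m$. The system $\cF_m/\cF'_m$ is pro-zero. Restriction to a dense open set defines maps $\cF_m'\to\cE_m$, whose limit on stalks at $y$ is $\gen_{\Omega,y}$. By Theorem~\ref{thm:constancy}, their kernels and cokernels have pro-zero stalks on $\Omega^\irr$.

Put $h^p(-)=\varinjlim_\cU H^p(\cU,-)$, over Zariski open sets $\cU\supset\Omega^\irr$. By Lemma~\ref{lem:prozero}, the systems $h^p(\cF_m)$ and $h^p(\cE_m)$ agree modulo pro-zero systems. By Lemma~\ref{lem:connected}, it follows that $h^p(\cF^j_m)$ is pro-zero for $0<p\leq i+1$, and that $h^0(\cF^j_m)\to(\cF^j_m)_s$ has pro-zero cokernel. The Leray spectral sequence now shows that
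\[
\varinjlim_\cU H^i(W_m|_\cU)\longrightarrow H^i(W_m(A_s))
\]
has pro-zero cokernel. The class $\alpha_m$ lifts to every higher level, so it is in the image.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on the semisimple rank; for a torus $\Op(A)$ is a point. By Proposition~\ref{prop:levi} we may assume that $A$ is irreducible, and we may take $G$ adjoint. By Corollary~\ref{cor:nonempty}, $\cT=W_m(A)$ is nonempty for large $m$. Let $(\alpha_m)\in H^i(A)$. It suffices to show that each such $\alpha_m\in H^i(\cT)$ is pulled back from a point. Below, $k$ and $k'$ are large compared with $i$.

By Lemma~\ref{lem:rescale}(3), the tautological oper structures over $\cT$ have the form $g_0u_yB$ with $u_y\in N_-(K)$. Define
\[
Y=N_-\times\bO,\qquad \mathsf A(u,C)=C^{g_0u}.
\]
Then $g_0uB$ is an oper structure on $\mathsf A(u,C)$. The points $(u_y,A^{(g_0u_y)^{-1}})$ form a family in $Y(K)$ on which $\mathsf A$ has the constant value $A$. Let $a$ be one of them and put $\Omega=\Omega_k(\mathsf A,a)$. By Lemma~\ref{lem:rescale}(1), this family is given by a continuous map $\iota:\cT\to\Omega^\irr$.

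Over $\Omega$ we have connections $A_\omega$ with oper structures $[v(\omega)]$, where $v:\Omega\to\Gamma_{m'}\otimes V$ is continuous and nowhere zero. By Lemma~\ref{lem:rescale}(2), after increasing $m'$, the map $v\circ\iota:\cT\to W_{m'}(A)$ is homotopic to the inclusion.

Next we parametrize the connections alone. There is $A_1\in\cC(K)$ such that all the $A_\omega$ lie in the image of the injective map
\[
\mathsf A':Y_\kappa(K)\to\cC(K),\qquad\mathsf A'(z)=A_1*\kappa(z).
\]
In the differential case take $A_1=0$. In the difference case apply Lemma~\ref{lem:rescale}(3) to the flags $A_\omega B$. Write $A=\mathsf A'(a')$ and put $\Omega'=\Omega_{k'}(\mathsf A',a')$. Lemma~\ref{lem:rescale}(1) gives a continuous map $\psi:\Omega\to\Omega'$ such that the connection at $\psi(\omega)$ is $A_\omega$. Then $\psi\circ\iota$ lands in
\[
\Omega'_0=\{p=0\}\cong\Gamma_{k'}\setminus0,
\]
where the family is constant, equal to $A$.

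Apply Lemma~\ref{lem:spread} to $\Omega'$ at a point of $\Omega'_0$. We obtain $\cU\supset(\Omega')^\irr$ and a class $\widetilde\alpha\in H^i(W_{m'}|_\cU)$ extending $\alpha_{m'}$. Since $\Omega_0'$ is $i$-connected, the restriction of $\widetilde\alpha$ to $\Omega'_0\times W_{m'}(A)$ is $1\otimes\alpha_{m'}$. Hence the pullback of $\widetilde\alpha$ along
\[
\cT\xrightarrow{\ \iota\ }\psi^{-1}(\cU)\xrightarrow{\ (\psi,v)\ }W_{m'}|_\cU
\]
is $\alpha_m$. The middle space is open in $\Omega$ and contains $\Omega^\irr$. It is $i$-connected by Lemma~\ref{lem:connected}, so $\alpha_m$ is pulled back from a point.
\end{proof}

\section{Non-degenerate oper structures}\label{sec:nondeg}

In this section we work in the differential case and prove Theorem~\ref{thm:nondeg} by induction on the semisimple rank. We may assume that $G$ is adjoint and, by Corollary~\ref{cor:nonempty}, that $A$ is reducible.

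After a gauge transformation, $A$ has values in the Lie algebra of a maximal parabolic $P=LU\supset B_-$. Let $\alpha$ be the simple root not in $L$, and put $e=e_{-\alpha}$. Grade $\fu=\bigoplus_{j\geq1}\fu_j$ by the multiplicity of $-\alpha$, and write $A=A_L+\sum A_j$. By induction we may assume that $A_L$ is in oper form for $L$. Then $A_L+fe\in\bO(K)$ for all $f\in K^\times$. Put
\[
A(\epsilon)=A_L+\textstyle\sum_j\epsilon^jA_j,\qquad\nabla=\partial-\ad A_L\ \text{ on }\fu(K).
\]
For $\epsilon\in\C^\times$, the connection $A(\epsilon)$ is $T(\C)$-conjugate to $A$. We will find a sufficiently generic oper structure on the $G$-connection $A_L=A(0)$ and deform it.

\subsection{A finite-dimensional problem}
Let $e'\in\fu(K)$. Let $\cO$ be the ring of an affine open subset of $X$ on which $A$ and $e'$ are regular and $\partial$ has no zeros or poles. The kernel and cokernel of $\nabla$ on $\fu(\cO)$ are de Rham cohomology groups, so they have finite dimensions $h^0$ and $h^1$. For a finite-dimensional subspace $H\subset\cO$, consider
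\[
\Psi(\epsilon,\xi,f)=A(\epsilon)^{\exp\xi}-A_L-fe',\qquad \epsilon\in\C,\quad\xi\in\fu(\cO),\quad f\in H.
\]
Its $\fu_j$-component is $\nabla\xi_j$ plus a term depending only on $\epsilon$, $f$ and $\xi_1,\dots,\xi_{j-1}$. Inductively, let $J_j\subset\fu_j(\cO)$ be the span of the values of that term for $\xi_i\in I_i$, $i<j$, and put $I_j=\nabla^{-1}(J_j)\subset\fu_j(\cO)$. These spaces are finite-dimensional. With $I=\bigoplus I_j$ and $J=\bigoplus J_j$, we obtain a polynomial map
\begin{equation}\label{eq:finite}
\Psi:\C\times I\times H\to J,\qquad\Psi(0)=0,\qquad\dim I-\dim J\geq h^0-h^1 .
\end{equation}

\begin{lemma}\label{lem:split}
The $G$-connection $A_L$ has an oper structure.
\end{lemma}

\begin{proof}
Take $e'=e$ and $\dim H>h^1$. By \eqref{eq:finite}, the zero set of $\Psi(0,\cdot,\cdot)$ has dimension greater than $h^0$. Its points with $f=0$ are the solutions of $\nabla\xi=0$, a space of dimension $h^0$. So there is a zero with $f\neq0$, and then $A_L^{\exp\xi}\in\bO(K)$.
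\end{proof}

\subsection{A generic oper structure}
Every oper structure $b$ on $A_L$ has the form $g^{-1}B$ with $g\in P(K)$. Indeed, if $b\in P\dot wB/B$, then $\Ad(\dot w^{-1})\mathfrak p$ meets $\bO$, so it contains $\fb_-$, and $\dot w\in L$. Put $e_b=\Ad(g^{-1})e\in\fu(K)$. It is well defined up to a scalar, because $P\cap B$ normalizes $\C e$.

\begin{lemma}\label{lem:cyclic}
There is an oper structure $b$ on $A_L$ such that $e_b$ is a cyclic vector of $(\fu(K),\nabla)$.
\end{lemma}

\begin{proof}
Start with any oper structure $b=g^{-1}B$, $g\in P(K)$. We use Section~\ref{sec:lift} with $R=\C$ and the constant family $A_L$. Take a good point $x\neq x_0$ and a formal coordinate with $\partial=d/dt$. Choose $\gamma\in P(\C[[t]])$ with $A_L^\gamma=0$ and $\gamma(0)=g(x)$.

For $\varphi\in\fg_{-1}[[t]]$, let $u_\varphi\in N_-(\C[[t]])$ solve $\partial(u)u^{-1}=\varphi$ with $u(0)=1$. Then $b=(u_{\varphi_0}\gamma)^{-1}B$ for some $\varphi_0$. For the flag $(u_\varphi\gamma)^{-1}B$, cyclicity means that the Wronskian of $\Ad(u_\varphi^{-1})e\in\fu[[t]]$ is nonzero.

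This holds for $\varphi_1=\sum_je_{-\alpha_j}/(t-j)$. Indeed, the monodromy of $u_{\varphi_1}$ around $j$ is conjugate in $N_-$ to $\exp(2\pi\sqrt{-1}\,e_{-\alpha_j})$. These elements generate a Zariski dense subgroup of $N_-$, and $\Ad(N_-)e$ spans $\fu$. So the coordinates of $\Ad(u_{\varphi_1}^{-1})e$ are linearly independent over $\C$. Fix a Taylor coefficient of the Wronskian that is nonzero at $\varphi_1$. It is a polynomial in the coefficients of $\varphi\bmod t^k$, for some $k$.

At $x$, use the local model
\[
M_n=\bigl\{\varphi\in\varphi_0+\mu(\varphi_1-\varphi_0)+\mu t^k\fg_{-1}[[t]][\mu]\bmod\mu^n\bigr\},\qquad\varphi\mapsto(u_\varphi\gamma)^{-1}B .
\]
It satisfies (M1) and (M2) with lattice $t^{k+1}\fn_-[[t]]$. Proposition~\ref{prop:glue} gives an oper structure on $A_L$ over $K_{\C[[\mu]]}$. For it, the chosen coefficient is a polynomial in $\mu$ that is nonzero at $\mu=1$. Oper structures with $e_b$ cyclic form an open subscheme of $W_m(A_L)$, and for large $m$ we have found a $\C((\mu))$-point of it. So it has a $\C$-point.
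\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nondeg}]
Take $b=g^{-1}B$ from Lemma~\ref{lem:cyclic} and $e'=e_b$. Shrink the affine open set so that the $\nabla^je'$ generate $\fu(\cO)$. Integration by parts gives $\fu(\cO)=\cO e'+\nabla\fu(\cO)$. Choose a finite-dimensional $H$ with $\fu(\cO)=He'+\nabla\fu(\cO)$.

The differential of \eqref{eq:finite} at the origin, restricted to $I\times H$, is $(\xi,f)\mapsto\nabla\xi-fe'$. It is onto $J$, because $He'\subset J$ and $I=\nabla^{-1}(J)$. By the implicit function theorem, $\Psi$ has zeros with $\epsilon\neq0$ and $f$ arbitrarily small. For such a zero,
\[
A(\epsilon)^{g\exp\xi}=(A_L+fe_b)^g=A_L^g+fe .
\]
Since $A_L^g\in\bO(K)$, the right side lies in $\bO(K)$ for all $f$ except one nonzero value. Hence $A(\epsilon)$ has an oper structure, and so does $A$.
\end{proof}

\end{document}
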